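\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathsf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bp}{\mathbf p}
\newcommand{\by}{\mathbf y}
\newcommand{\br}{\mathbf r}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\dist}{dist}

\title{A roughening transition for the contact line\\ of weakly pinned Gaussian random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Under macroscopic boundary conditions, the scaling limit of a weakly pinned Gaussian field meets the substrate along a free boundary, the contact line. We study this line on the lattice scale. For $d=2$ we prove a roughening transition: the mean square width of the line is of order $\log N$ when the pinning free energy $\xi$ is less than $\pi$, and stays bounded when the pinning is strong. It never exceeds $(1+o(1))\log N/(2\pi\xi)$. For $d\ge3$ the width is bounded for every strength of pinning.
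\end{abstract}

\section{Introduction and main result}

A Gaussian interface which is attracted to height zero, and held at macroscopic height on the boundary, can lie flat on part of its domain. Large deviation principles and laws of large numbers for such shapes were obtained in \cite{BI,FSa} and by Bolthausen, Chiyonobu and Funaki \cite{BCF}. They locate the edge of the flat part on the macroscopic scale. For $d=1$ its fluctuations are also known \cite{BFO}. We determine how rough the edge is for $d\ge2$, in the model of \cite{BCF}, and find a phase transition which the macroscopic shape does not show.

\subsection{The model}

Let $d\ge2$, let $N$ be a power of two, and put $\T=(\Z/N\Z)^{d-1}$ and $n=N^{d-1}$. The cylinder $D_N=\{0,\dots,N\}\times\T$ has sites $i=(x,y)$ and interior $D_N^\circ=\{0<x<N\}$. The sites with a given $y$ form a \emph{row}. For $a,b,\eps>0$ consider
\begin{equation}
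\mu_N(d\phi)\propto\exp\Big\{-\frac12\sum_{\la i,j\ra\subset D_N}(\phi_i-\phi_j)^2\Big\}\prod_{i\in D_N^\circ}\big(d\phi_i+\eps\delta_0(d\phi_i)\big),
\end{equation}
with $\phi(0,\cdot)=aN$ and $\phi(N,\cdot)=bN$. Let $Z_U^\eps$ be the partition function on a set $U$ with zero boundary values. The pinning free energy and the contact slope are
\[
\xi=\lim|U|^{-1}\log(Z_U^\eps/Z_U^0),\qquad s=\sqrt{2\xi},
\]
where the limit is along cubes of $\Z^d$. As a function of $\eps>0$, $\xi$ is positive and increases continuously from $0$ to $\infty$.

\subsection{The contact line}

The rate functional of the rescaled field is $\Sigma(g)=\frac12\int|\nabla g|^2-\xi|\{g=0\}|$. It has two candidate minimizers \cite{BCF}. One is the affine profile $\bar h$, with $\Sigma(\bar h)=(a-b)^2/2$. The other exists if $a+b<s$, which we always assume:
\[
\hat h(t)=(a-st_1)_++(b-s(1-t_1))_+,\qquad \Sigma(\hat h)=s(a+b)-\xi .
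\]
It is a minimizer if and only if $\sqrt a+\sqrt b\le\sqrt s$. Equality is the critical case of \cite{BCF}, where $\hat h$ is shown to be selected for $d\ge3$ and large $\eps$.

Let $\Omega$ be the event that $\phi$ has a zero in every row. We describe the phase $\hat h$ by $P=\mu_N(\,\cdot\mid\Omega)$, with expectation $E$. If $\hat h$ is the only minimizer, then $\mu_N(\Omega^c)\le e^{-cN}$ (Lemma \ref{lem:apriori}), so our results hold equally for $\mu_N$.

Let $X(y)$ and $Y(y)$ be the first and the last zero of $\phi(\cdot,y)$. We call the graph of $X$ the \emph{contact line}. It lies near $x_*=aN/s$. Its width $w_N$ is defined by
\[
w_N^2=\frac1n\sum_yE\big(X(y)-\bar X\big)^2,\qquad \bar X=\frac1n\sum_yX(y).
\]

\subsection{Main result}

\begin{theorem}\label{thm:2}
Let $d=2$. For every $\eps>0$,
\begin{equation}\label{upper}
\limsup_{N\to\infty}\frac{w_N^2}{\log N}\le\frac1{2\pi\xi}.
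\end{equation}
If $\xi<\pi$, the contact line is rough:
\begin{equation}\label{lower}
\liminf_{N\to\infty}\frac{w_N^2}{\log N}>0.
\end{equation}
For strong pinning it is rigid: for each $\eta>0$ there is $\eps_0(\eta)$ such that
\begin{equation}\label{rigid}
\limsup_{N\to\infty}\max_{y,y'}E\big(X(y)-X(y')\big)^2\le\eta\qquad\text{if }\eps\ge\eps_0(\eta).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:3}
Let $d\ge3$. For every $\eps>0$ there is $C$ such that $\|X(y)-X(y')\|_{L^p(P)}\le Cp^C$ for all $N,y,y'$ and $p\ge1$.
\end{theorem}

\begin{remark}
For $d=2$, \eqref{onesite} below gives $\xi\le\log(1+\eps\sqrt{2/\pi})$, so \eqref{lower} covers all $\eps\le27$. For fixed $a,b$ with $\sqrt a+\sqrt b<(2\pi)^{1/4}$, both regimes occur under $\mu_N$ itself as $\eps$ varies.
\end{remark}

According to Joanny and de Gennes \cite{JG}, a deformation of a contact line with wave number $k$ has stiffness $s^2|k|$. A Gaussian line with this stiffness has exactly the width allowed by \eqref{upper}. The lattice should add a periodic potential, which leads to the model of Schmid \cite{Sc}, whose predicted transition corresponds to $\xi=\pi$.

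The closest rigorous results we know concern the discrete Gaussian chain with $1/r^2$ interaction, where this elasticity is put in by hand. That chain is rigid at low temperature \cite{FZ} and rough at high temperature \cite{Ga}. For one special coupling it is also rough at the self-dual point \cite{KH}. See \cite{CDL} for other exponents. These proofs use the explicit Hamiltonian of the chain. No such description of the law of $X$ is available, and we do not construct one.

We expect that $w_N^2/\log N\to1/(2\pi\xi)$ for $\xi<\pi$, and that rigidity begins at $\xi=\pi$. Neither is proved here. We locate the average $\bar X$ only within $O(\sqrt N)$, and we do not address which minimizer is selected in the critical case. We take $N$ to be a power of two so that dyadic blocks tile $\T$.

\subsection{Outline of the proof}

Section 2 shows that the energy in excess of that of $\hat h$ is bounded per row. Section 3 treats each row as one spin. Reflection positivity then localizes this bound and gives Gaussian domination for gradients transversal to the rows. In Section 4, harmonicity to the left of the line turns these gradient bounds into Theorem \ref{thm:3} and \eqref{upper}.

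The lower bound \eqref{lower} is proved in Section 5. A unit step of the line, or \emph{kink}, has energy $(\xi/\pi)\log L$ and entropy $\log L$ on scale $L$, as in Thouless' argument \cite{Th}. By sliding a piece of the line by one lattice unit, we show that kinks saturate Gaussian domination up to a constant. Their average over positions is a multiplicative chaos, which is uniformly integrable if $\xi<\pi$. This forces fluctuations on every long enough range of scales. Section 6 proves \eqref{rigid} by an induction on scales in the style of \cite{FS,DGT}.

Constants $c,C$ do not depend on $N$, which is always large. Distances between sites are graph distances. For standard estimates on harmonic functions and random walks see \cite{LL}.

\section{Estimates on partition functions}

\subsection{Conditioning on the zeros}

Let $G_U$ be the covariance of the unpinned field on $U$. It is an effective resistance on the diagonal, so $1/2d\le G_U(i,i)\le\dist(i,U^c)$.

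Let $A=\{i:\phi_i=0\}$. Given $A$, we have $\phi=h+\zeta$. Here $h\ge0$ has the boundary values of $\phi$, vanishes on $A$ and is harmonic elsewhere, and $\zeta$ is centered Gaussian with covariance $G=G_{D_N^\circ\setminus A}$. The unnormalized weight of $A$ is
\begin{equation}\label{weight}
\eps^{|A|}Z^0_{D_N^\circ\setminus A}\,e^{-\frac12\|\nabla h\|^2}.
\end{equation}
A \emph{form} is a function on the edges, oriented in the positive coordinate directions. We use the $\ell^2$ norm and inner product for forms. A form is \emph{transversal} if it vanishes on the edges parallel to $e_1$. The form $\nabla\zeta$ is an orthogonal projection of white noise, so $\la\beta,\nabla\zeta\ra$ has variance at most $\|\beta\|^2$.

A \emph{ferromagnet} is a finite system with weight $\prod e^{J_{ij}\phi_i\phi_j}\prod e^{J_i\phi_i}\lambda_i(d\phi_i)$, where $J_{ij},J_i\ge0$ and the $\lambda_i$ are even. Ginibre's inequality \cite{Gi} states that power series in the $\phi_i$ and $|\phi_i|$ with nonnegative coefficients have nonnegative means and covariances in a ferromagnet. The pinned field is one, with $\lambda_i(d\phi)=e^{-d\phi^2}(d\phi+\eps\delta_0)$.

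\subsection{Zero boundary conditions}

\begin{lemma}\label{lem:Z}
There are numbers $q^\eps$, $\eps\ge0$, and $C=C(d)$ such that $\xi=q^\eps-q^0$, $|q^\eps-\log(1+\eps)|\le C$, and $Z_U^\eps\le e^{q^\eps|U|+Cn}$ for all $U\subset D_N^\circ$. For slabs $U=\{x_1<x<x_2\}$ we also have $Z_U^\eps\ge e^{q^\eps|U|-Cn}$.
\end{lemma}

\begin{proof}
Expanding in the zeros and using $Z^0_U/Z^0_{U\setminus\{i\}}=\sqrt{2\pi G_U(i,i)}$ gives
\begin{equation}\label{onesite}
\eps+\sqrt{\pi/d}\le Z_U^\eps/Z^\eps_{U\setminus\{i\}}\le\eps+\sqrt{2\pi\dist(i,U^c)} .
\end{equation}
So deleting a site adjacent to $U^c$ lowers $\log Z^\eps_U$ by $\log(1+\eps)+O(1)$. By Ginibre's inequality the ratio in \eqref{onesite} increases with $U$. Let $q^\eps$ be the supremum of its logarithm over finite $U\subset\Z^d$ whose lexicographically last site is $i$. Adding sites in lexicographic order shows that $Z_U^\eps\le e^{q^\eps|U|}$ in $\Z^d$, and that $|U|^{-1}\log Z_U^\eps\to q^\eps$ along cubes.

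Fill a large cube with copies of a box $U$ separated by walls of thickness one, and delete the walls site by site. This gives $Z^\eps_U\ge e^{q^\eps|U|-C|\partial U|}$. Finally, a subset of the cylinder becomes a subset of $\Z^d$ when its $O(n)$ sites with a vanishing $y$-coordinate are deleted, which we do in order of increasing $x$.
\end{proof}

The next lemma adds zeros to a configuration, as in \cite{IV}.

\begin{lemma}\label{lem:gap}
Fix disjoint row segments $I$ in a set $V$. Let $\mathcal A$ be a family of subsets of $V$, each of which avoids every $I$ but has a point in its row within distance $k_I\ge1$ of it. Then
\[
\sum_{A\in\mathcal A}\eps^{|A|}Z^0_{V\setminus A}\le Z_V^\eps\prod_IC\sqrt{k_I}\,e^{-c|I|}.
\]
\end{lemma}

\begin{proof}
Choose $m$ with $\eps\sqrt{m/4\pi}\ge e$. Cut $\lfloor|I|/m\rfloor$ consecutive pieces of length $m$ from $I$, starting at the end closer to the given point, and add one point of each piece to $A$. By \eqref{onesite} for $Z^0$, the first point multiplies the weight by at least $\eps/\sqrt{2\pi(k_I+m)}$ and each later one by at least $\eps/\sqrt{4\pi m}$. Each point has $m$ positions, and the new set determines $A$.
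\end{proof}

\subsection{The excess energy}

Let $\chi$ be the form which equals $1$ on the edges of row $y$ to the left of $X(y)$, equals $-1$ on those to the right of $Y(y)$, and vanishes on all other edges. Put $\omega=\nabla h+s\chi$, and let $\mathcal E(y)$ be the sum of $\omega^2$ over row $y$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{position}
\mathcal E(y)\ge s^2(X(y)-x_*)^2/N .
\end{equation}
A \emph{$(g,k)$-gap} of row $y$ consists of $g$ consecutive sites outside $A$ with $X(y)<x\le\min(Y(y),X(y)+k)$.

\begin{proposition}\label{prop:excess}
We have
\begin{equation}\label{excess}
Ee^{c\|\omega\|^2}\le e^{Cn},\qquad \|\omega\|^2\ge\frac{s^2}{16d}\sum_{\la y,y'\ra}|X(y)-X(y')| .
\end{equation}
For $\eps\ge\eps_1(d)$ one can take $c=1/8$ and $C=C(d)$. Moreover, the probability that every row has a $(g,k)$-gap is at most $(Ck^2e^{-cg})^n$.
\end{proposition}

\begin{proof}
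Divide $\T$ into cubes of side $K$, a power of two. Let $\hat X$ be the minimum of $X$ and $\hat Y$ the maximum of $Y$ on each cube, and define $\hat\omega$ from them as above. Put $V=\{\hat X(y)\le x\le\hat Y(y)\}$, $W=D_N^\circ\setminus V$ and
\[
J=\sum_{\la y,y'\ra}\big(|\hat X(y)-\hat X(y')|+|\hat Y(y)-\hat Y(y')|\big),\qquad J'=\sum_y(X-\hat X+\hat Y-Y)(y).
\]

Let $e$ be a transversal unit vector. If $[x,x+K]$ lies between $\hat X(y)$ and $\hat X(y+Ke)$, then $\hat\omega$ has circulation of modulus at least $sK$ around the square $[x,x+K]\times[y,y+Ke]$. So $\hat\omega^2$ sums to at least $s^2K/4$ on its boundary. For given $y,e$ there are at least $|\hat X(y)-\hat X(y+Ke)|-K+1$ such squares, and an edge lies on at most $2dK$ squares. Averaging with the same bound for $\hat Y$, we get
\begin{equation}\label{circ}
\|\hat\omega\|^2\ge\frac{s^2K}{16d}J-s^2(K-1)n .
\end{equation}
The case $K=1$ gives the second part of \eqref{excess}.

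Expanding the square gives
\begin{equation}\label{calib}
\tfrac12\|\nabla h\|^2+\xi(|W|+2n)=s(a+b)Nn+\tfrac12\|\hat\omega\|^2-s\sum_y\big(h(\hat X(y),y)+h(\hat Y(y),y)\big).
\end{equation}
The last term vanishes if $K=1$. In general its modulus is at most $\frac18\|\hat\omega\|^2+Cn$, since each site in the sum is joined to a zero by at most $dK$ transversal edges.

Keep only the configurations with $X\equiv\lfloor x_*\rfloor$ and $Y\equiv N-\lfloor bN/s\rfloor$, for which $\|\omega\|^2\le n$. By \eqref{weight}, \eqref{calib} and Lemma \ref{lem:Z}, the total weight of $\Omega$ satisfies
\begin{equation}\label{ZOmega}
Z(\Omega)\ge\exp\big\{q^\eps|D_N^\circ|+2\xi n-s(a+b)Nn-Cn\big\},
\end{equation}
where $C=C(d)$ if $\eps\ge1$.

Now fix $X$ and $Y$. The sites with $\min_{|y'-y|\le1}\hat X(y')-1\le x<\hat X(y)$ form a connected set. Together with its analogue for $\hat Y$, it has at most $2n+J$ sites and separates $V$ from the rest of $W$. Delete these two sets using \eqref{onesite}. Then apply Lemma \ref{lem:gap} to the segments $[\hat X(y),X(y))$ and $(Y(y),\hat Y(y)]$, and use Lemma \ref{lem:Z}. The sum over $A$ with the given $X,Y$ satisfies
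\[
\sum_A\eps^{|A|}Z^0_{D_N^\circ\setminus A}\le\exp\big\{q^0|W|+q^\eps|V|+C_0J-2cJ'+Cn\big\},\qquad C_0=C_0(d).
\]
Take the least $K$ with $s^2K\ge64d(C_0+1)$. Then \eqref{circ}--\eqref{ZOmega} yield
\[
E\big[e^{\frac18\|\hat\omega\|^2+cJ'};\,X,Y\text{ as given}\big]\le e^{Cn-J-cJ'} .
\]
The right side sums to at most $e^{Cn}$, as one sees by summing $\hat X,\hat Y$ along a spanning tree of $\T$. Since $\|\omega\|^2\le2\|\hat\omega\|^2+2s^2J'$, \eqref{excess} follows. For large $\eps$ we have $K=1$, $J'=0$ and $\hat\omega=\omega$, and all constants used depend only on $d$. For the last assertion, fix the position of one gap in each row, in at most $k^n$ ways, and include the gaps among the segments.
\end{proof}

\section{Reflection positivity}

\subsection{Chessboard estimates}

Regard $\varphi_y=\phi(\cdot,y)$ as a spin in $\mathbb R^{N-1}$. Both $\mu_N$ and $P$ are proportional to $\exp\{-\frac12\sum_{\la y,y'\ra}|\varphi_y-\varphi_{y'}|^2\}\prod_y\nu(d\varphi_y)$ for some finite measure $\nu$. Every such measure satisfies the following three inequalities \cite{FSS,FILS,Bi}. For $F_y\ge0$,
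\begin{equation}\label{chess1}
E\prod_yF_y(\varphi_y)\le\prod_y\Big(E\prod_{y'}F_y(\varphi_{y'})\Big)^{1/n}.
\end{equation}
Tile $\T$ by $m$ closed cubes of dyadic side at most $N/2$. If $F_1\ge0$ depends on the spins of one cube and $F_1,\dots,F_m$ are its images under reflections in the faces, then
\begin{equation}\label{chess2}
E\prod_{j\in S}F_j\le\Big(E\prod_{j\le m}F_j\Big)^{|S|/m}.
\end{equation}
Finally, with $\ee(\beta)=\exp\{\la\beta,\nabla\phi\ra-\frac12\|\beta\|^2\}$, Gaussian domination states that
\begin{equation}\label{GD}
E\,\ee(\alpha)\le1\qquad\text{for every transversal form }\alpha .
\end{equation}

\begin{lemma}\label{lem:apriori}
{\rm(1)} $E\,\mathcal E(y)\le C$ and $P(|X(y)-x_*|>t\sqrt N)\le Ce^{-ct^2}$. The same tail bound holds for $Y(y)-(N-bN/s)$.\\
{\rm(2)} $E\exp\{c\sum_{\la y,y'\ra\in S}|X(y)-X(y')|\}\le e^{C|S|}$ for every set $S$ of edges of $\T$.\\
{\rm(3)} A given row has a $(g,k)$-gap with probability at most $Ck^2e^{-cg}$.\\
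{\rm(4)} If $\Sigma(\hat h)<\Sigma(\bar h)$, then $\mu_N(\Omega^c)\le e^{-cN}$.
\end{lemma}

\begin{proof}
Parts (1) and (3) follow from Proposition \ref{prop:excess}, translation invariance, \eqref{position} and \eqref{chess1}. For (2) use \eqref{chess2} with unit cubes. For (4), by \eqref{chess1} a row has no zero with $\mu_N$-probability at most $\mu_N(A=\emptyset)^{1/n}$. By \eqref{ZOmega} this is at most $Ce^{-N(\Sigma(\bar h)-\Sigma(\hat h))}$.
\end{proof}

\subsection{Forms which follow the contact line}

Given $A$, call two forms \emph{equivalent} if they differ by $\nabla u$, where $u$ vanishes on $A$ and on the boundary. The substitution $\phi\to\phi+u$ and Jensen's inequality give
\begin{equation}\label{gauge}
E[\ee(\beta+\nabla u)\mid A]=E[\ee(\beta)\mid A]\ge e^{\la\beta,\nabla h\ra-\frac12\|\beta\|^2}.
\end{equation}
We also need \eqref{GD} for forms whose position is random.

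\begin{lemma}\label{lem:adapt}
Let $\alpha_t$, $0<t<N$, be transversal forms supported in $\{|y|\le\ell\}$, with $\|\alpha_t\|\le1$. Then $\|\la\alpha_{X(0)},\nabla h\ra\|_p\le C(p+\log2\ell)$.
\end{lemma}

\begin{proof}
By Jensen's inequality it suffices to show $EF\le C\ell$ for $F=\exp\la\alpha_{X(0)},\nabla\phi\ra$. If $\ell>N/8$, sum \eqref{GD} over $t$. Otherwise we may take $\ell$ dyadic. Use \eqref{chess2} with cubes of side $2\ell$, whose centers $y_1,\dots,y_m$ are listed so that consecutive cubes are adjacent. By \eqref{GD} and the Cauchy--Schwarz inequality,
\[
(EF)^m\le e^{Cm}\sum_{t_1,\dots,t_m}P\big(X(y_j)=t_j\ \forall j\big)^{1/2}\le e^{Cm}\Big(\sum_te^{-\Phi(t)}\Big)^{1/2}\big(Ee^{\Phi}\big)^{1/2},
\]
where $\Phi(t)=\frac c\ell\sum_j|t_{j+1}-t_j|$ is evaluated at $t_j=X(y_j)$ in the last factor. That factor is at most $e^{Cm}$ by Lemma \ref{lem:apriori}(2), and the sum is at most $N(C\ell)^m$. Finally $N^{1/m}\le N^{2\ell/N}\le C\ell$.
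\end{proof}

For $d=2$, let $T_v$ be the operator on $L^2(\nu)$ with kernel $e^{-|\varphi'-\varphi-v|^2/2}$, divided by $Z(\Omega)^{1/N}$. By Fourier transform, $T_v=S^*U_vS$ with $U_v$ unitary and $U_0=1$. Hence the Schatten norms satisfy $\|T_v\|_N\le\|T_0\|_N=1$.

\begin{lemma}\label{lem:adapt2}
Let $d=2$, let $y_1,\dots,y_k$ be distinct, and let $\alpha_0$ be a fixed transversal form. For $j\ge1$ let $\alpha_j$ be a form on the edges between rows $y_j$ and $y_j+1$ which is a function of $(X(y_j),X(y_j+1))$. Then
\[
E\big[\ee(\alpha_0+\dots+\alpha_k);\ |X(y_j+1)-X(y_j)|\le K\ \forall j\big]\le(4K+2)^k .
\]
\end{lemma}

\begin{proof}
Let $\Pi_t$ be multiplication by $1_{\{X=t\}}$. Fix the $k$ jumps. The expectation is then the trace of a product of $N$ operators, $k$ of the form $\sum_t\Pi_tT_{v(t)}\Pi_{t+l}$ and the others of the form $T_v$. The terms of such a sum have orthogonal ranges and orthogonal initial spaces, so its norm is at most $N^{1/N}\le2$. Apply H\"older's inequality for traces.
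\end{proof}

\section{Proof of Theorem \ref{thm:3} and of the upper bound \eqref{upper}}

\subsection{The profile along a row}

Put $\mathsf l(r)=\log^2(2+r)$ if $d=2$, and $\mathsf l(r)=1$ if $d\ge3$. Let $F_r(y)$ be the maximum of $|h(x,y)-aN(1-x/X(y))|$ over $(X(y)-r)_+\le x\le X(y)$. The following contains Theorem \ref{thm:3}.

\begin{proposition}\label{prop:profile}
For $p,r\ge1$ we have $\|F_r(y)\|_p\le Cp^C\mathsf l(r)$ and $\|X(y)-X(0)\|_p\le Cp^C\mathsf l(|y|)$.
\end{proposition}

\begin{proof}
Let $\mathcal R_r$ be the event that $|X(y)-X(0)|\le r/2$ for all $|y|\le2\delta r$. For small $\delta$, Lemma \ref{lem:apriori}(2) gives $P(\mathcal R_r^c)\le Ce^{-cr}$.

For $0<r<X(0)$ let $g(r)$ be the second difference of $h$ in $x$ at $i=(X(0)-r,0)$, and put $g(r)=0$ for larger $r$. Since $h$ is harmonic at $i$, $-g(r)$ is the transversal Laplacian of $h$ there. So $\|g(r)\|_p\le Cp$ by Lemma \ref{lem:adapt}.

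Let $r\ge10/\delta$. On $\mathcal R_r$, the transversal differences $f$ of $h$, continued oddly across $x=0$, are harmonic in the ball of radius $\delta r$ about $i$. In the ball of half this radius they satisfy
\begin{equation}\label{interior}
|f|+r|\nabla f|\le Cr^{-d/2}\|f\|_{\ell^2(\text{ball})}.
\end{equation}
By duality, $g(r)=\la\alpha_{X(0)},\nabla h\ra$ on $\mathcal R_r$, for transversal forms with $\|\alpha_t\|\le Cr^{-1-d/2}$. Lemma \ref{lem:adapt}, with the crude bound on $\mathcal R_r^c$, gives $\|g(r)\|_p\le Cp^Cr^{-1-d/2}\log2r$. The Green's function of the interval $[0,X(0)]$ gives $F_r(0)\le\sum_{r'}\min(r,r')|g(r')|$, and the first claim follows.

For the second, the triangle inequality lets us assume $r=\lceil10|y|/\delta\rceil\le x_*/4$. On $\mathcal R_r\cap\{X(0)\ge x_*/2\}$ put $x=X(0)-r$. Then
\[
c|X(y)-X(0)|\le aNx\Big|\frac1{X(0)}-\frac1{X(y)}\Big|\le F_r(0)+F_{2r}(y)+|h(x,y)-h(x,0)| .
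\]
By \eqref{interior}, the last difference is $\la\alpha_{X(0)},\nabla h\ra$ with $\|\alpha_t\|\le Cr^{1-d/2}$, so Lemma \ref{lem:adapt} applies. The complementary event has probability at most $Ce^{-cr}$ and is handled by Lemma \ref{lem:apriori}(2).
\end{proof}

\subsection{Fourier modes}

From now on $d=2$. Let $\cW=\{|X(y)-x_*|\le N^{0.6}\ \forall y\}$, so that $P(\cW^c)\le e^{-N^{0.1}}$. Put $t_-=\min X$ and $t_*=\lfloor x_*-N^{0.6}\rfloor-2$. For $k\in\frac{2\pi}N\Z\cap(-\pi,\pi]$ let
\[
h_k(x)=\frac1N\sum_yh(x,y)e^{-iky},\qquad \mathcal V(x)=\sum_{k\ne0}|h_k(x)|^2 .
\]
Define $\kappa\ge0$ by $\cosh\kappa=2-\cos k$. Then $\kappa\asymp|k|$, $\kappa=|k|+O(|k|^3)$, and
\begin{equation}\label{decay}
h_k(x)=h_k(t)\frac{\sinh\kappa x}{\sinh\kappa t}\qquad(k\ne0,\ x\le t\le t_-).
\end{equation}

Proposition \ref{prop:profile} with $p=\log N$ shows that $\max X-t_-\le\log^CN$ with probability $1-O(N^{-10})$. Its bound on $F_r$ with $r=\log^CN$ then gives $\|h(t_-,y)-s(X(y)-t_-)\|_2\le C(\log\log N)^2$. Therefore
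\begin{equation}\label{width}
s\,w_N=E[\mathcal V(t_-);\cW]^{1/2}+O\big((\log\log N)^2\big).
\end{equation}

\begin{lemma}\label{lem:Neumann}
Fix $t$, and let $Q$ be the operator on functions on $\T$ of mean zero with symbol $Q_k=\cosh\kappa-1+\sinh\kappa\coth\kappa t-1/t$. For $f$ of mean zero,
\[
E\big[e^{\la f,h(t,\cdot)\ra};\,t_-\ge t\big]\le e^{\frac12\la f,Q^{-1}f\ra}.
\]
Moreover $Q_k\ge\kappa-1/t$ and $Q_k\ge c|k|\min(1,|k|t)$, with an absolute $c$.
\end{lemma}

\begin{proof}
Let $g$ be harmonic for $0<x<t$, with $g(0,\cdot)=0$ and $g(t,\cdot)=Q^{-1}f$. On the edges of $[0,t]\times\T$ put $\beta=\nabla g-t^{-1}g(t,y)e_1$, and put $\beta=0$ elsewhere. Summation by parts gives $\|\beta\|^2=\la f,Q^{-1}f\ra$ and $\la\beta,\nabla h\ra=\la f,h(t,\cdot)\ra$. If $t_-\ge t$, then $\beta$ is equivalent to a fixed transversal form, through $u=(g-\frac xtg(t,y))1_{\{x\le t\}}$. Apply \eqref{gauge} and \eqref{GD}. The bounds on $Q_k$ follow from $Q_k\ge\kappa\coth\kappa t-1/t$.
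\end{proof}

\begin{proof}[Proof of \eqref{upper}]
Call $k\ne0$ low if $N|k|\le\log^2N$, and high otherwise. For low $k$, \eqref{decay} gives $|h_k(t_-)|\le2|h_k(t_*)|$ on $\cW$, and the lemma gives $E[|h_k(t_*)|^2;\cW]\le C/(N|k|)$. So the low modes contribute $O(\log\log N)$.

Integrate the lemma against a Gaussian $f$ carried by the high modes. For $\lambda=\log N$ and $t\ge t_*$ we get
\[
E\Big[\exp\Big\{\lambda\sum_{\rm high}|h_k(t)|^2\Big\};\,t_-\ge t\Big]\le\prod_{\rm high}\Big(1-\frac{2\lambda}{NQ_k}\Big)^{-1/2}\le N^{(1+o(1))\lambda/\pi}.
\]
Summing over $t$ and using Jensen's inequality, $E[\mathcal V(t_-);\cW]\le(\pi^{-1}+o(1))\log N$. Now use \eqref{width} and $s^2=2\xi$.
\end{proof}

\section{Proof of the lower bound \eqref{lower}}

\subsection{Kink forms}

Assume $\xi<\pi$. The infimum of $\int(1+z^2)\Theta'(z)^2dz$ over functions rising from $0$ to $1$ is $1/\pi$, and $s^2/\pi<2$. So we can fix $\delta\le1/8$ and a smooth $\Theta$, equal to $0$ for $z\le-1/2\delta$ and to $1$ for $z\ge1/2\delta$, such that
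\begin{equation}\label{gamma}
\gamma^2:=s^2\int(1+z^2)\Theta'(z)^2dz<2,\qquad\gamma^2-s^2/\pi<\gamma^4/200 .
\end{equation}

Let $L\in[N^{0.7},N^{0.9}]$ be dyadic. Consider pairs $\bp=(p_0,p_1)$ of sites $p_j=(t_j,y_j)$ with
\[
0\le y_0<L,\qquad2L\le y_1<3L,\qquad x_*-3L\le t_j\le x_*+L .
\]
Put $S=\{y_0<y\le y_1\}$, $T=\lfloor x_*/2\rfloor$ and $\tau(x)=\min(1,x/T)$. Let $\alpha_\bp$ be the transversal form equal to $(-1)^js\tau(x)$ on the edges from $(x,y_j)$ to $(x,y_j+1)$ with $x\le t_j$, and zero elsewhere.

We spread $\alpha_\bp$ over two cones. Let
\[
\vartheta_j(x,y)=\Theta\Big(\frac{y-y_j-1/2}{t_j+1-x}\Big)\quad(x\le t_j),\qquad\vartheta_j(x,y)=1_{\{y>y_j\}}\quad(x>t_j).
\]
Let $\psi(x)$ be $0$ for $x\le x_*-5L$, $1$ for $x\ge x_*-4L$, and affine in between. Define
\[
\beta_\bp=\alpha_\bp+s\nabla\big(\psi(\vartheta_0-\vartheta_1)-\tau1_S\big).
\]
On $\cW$, the forms $\alpha_\bp$ and $\beta_\bp$ are equivalent whenever $A$ misses the cones $\{x<t_j+1-2\delta|y-y_j-\frac12|\}$.

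For $x\ge x_*-4L$, $\beta_\bp$ is the difference of two translates of one form, centered at $p_0$ and $p_1$. That form consists of the edge integrals of a smooth field, homogeneous of degree $-1$, whose squared norm between radii $R_1$ and $R_2$ is $\gamma^2\log(R_2/R_1)$. Further left, $\beta_\bp$ is $O(1/L)$ on $O(L^2)$ edges, and $O(1/N)$ on $O(NL)$ edges. Two translates centered at $p$ and $p'$ differ by $O(|p-p'|/R^2)$ at distance $R\ge2|p-p'|+C$. Hence
\begin{equation}\label{log}
\la\beta_\bp,\beta_{\bp'}\ra=\gamma^2\sum_{j=0,1}\log\frac L{1+|p_j-p_j'|}+O(1).
\end{equation}
For dyadic $r_0,r_1\le L$, let $\beta_\bp^\br$ be the average of $\beta$ over the pairs $(p_j-l_je_1)_j$ with $0\le l_j<r_j$. If $|p_j-p'_j|\le Cr_j$, then \eqref{log} gives
\begin{equation}\label{smear}
\|\beta_\bp^\br\|^2,\ \la\beta^\br_\bp,\beta_{\bp'}\ra=v(\br)+O(1),\qquad v(\br)=\gamma^2\log\frac{L^2}{r_0r_1}.
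\end{equation}

We now attach these forms to the line. Let $K$ be a large integer. For $\by=(y_0,y_1)$ put
\[
m_0=X(y_0),\qquad m_1=X(y_1+1),\qquad\bp(\by)=\big((m_j-3K,y_j)\big)_j,\qquad\beta(\by)=\beta_{\bp(\by)},
\]
and let $\cG(\by)$ be the part of $\cW$ where $|X(y)-m_j|\le K+1+\delta|y-y_j|$ for all $y$ and $j$. On this event the two cones, and their translates to the left, miss $A$.

\begin{proposition}\label{prop:kink}
There are $K$ and $c>0$ such that, for all $L$ and $\by$ as above,
\[
\sum_{\sigma=\pm1}E\big[\ee(\sigma\beta(\by));\,\cG(\by)\big]\ge c .
\]
\end{proposition}

We first deduce \eqref{lower} from this.

\subsection{A multiplicative chaos of kinks}

Let $M_\sigma=L^{-2}\sum_\by\ee(\sigma\beta(\by))1_{\cG(\by)}$, so that $E(M_++M_-)\ge c$. The next bound is a version of the fractional moment argument of \cite{KP}.

\begin{lemma}\label{lem:UI}
If $0<\lambda<1$ and $(1+\lambda)\gamma^2<2$, then $EM_\sigma^{1+\lambda}\le C$.
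\end{lemma}

\begin{proof}
We treat $\sigma=1$; the other sign is identical. Given $\by$ and $\br$, let $M_{\by,\br}$ be the contribution to $M_+$ of those $\by'$ with $r_j/2<1+|y_j-y_j'|\le r_j$. Write $\beta=\beta(\by)$, $\beta'=\beta(\by')$ and $\beta^*=\beta^\br_{\bp(\by)}$. Comparing exponents gives
\[
\ee(\beta)\,\ee(\beta')^\lambda=\ee(\beta+\lambda\beta^*)^{1-\lambda}\Big[e^{\Phi}\,\ee\big(\beta+\beta'-(1-\lambda)\beta^*\big)\Big]^\lambda,
\]
where $\Phi=\la\beta,\beta'\ra-(1-\lambda)\la\beta',\beta^*\ra+\frac{1-\lambda}2\|\beta^*\|^2$. On $\cG(\by)\cap\cG(\by')$, \eqref{log} and \eqref{smear} give $\Phi=\frac{1+\lambda}2v(\br)+O(1)$.

By \eqref{gauge} and Lemma \ref{lem:adapt2}, the two factors $\ee(\cdot)$ on the right have bounded expectations on $\cG(\by)$ and on $\cG(\by)\cap\cG(\by')$ respectively. The first does not depend on $\by'$. Raise the identity to the power $1/\lambda$, sum over $\by'$, return to the power $\lambda$ and use H\"older's inequality. This gives
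\[
E\big[\ee(\beta)M_{\by,\br}^\lambda;\,\cG(\by)\big]\le C\Big(\frac{r_0r_1}{L^2}\Big)^{\lambda(1-(1+\lambda)\gamma^2/2)} .
\]
The right side is summable over $\br$, and $M_+^\lambda\le\sum_\br M^\lambda_{\by,\br}$.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
Let $R$ be a large dyadic constant and $r=L/R$. Constants depend on $R$ only where indicated. Round $y_j$ down to $\hat y_j\in r\Z$. Let $\hat\beta$ be the form $\beta^{(r,r)}_\bp$ for $p_j=(t_*,\hat y_j)$, and $\hat\alpha$ the same average of the forms $\alpha$. There are $R^2$ such pairs of forms. They are deterministic, and $\hat\alpha$ is equivalent to $\hat\beta$ on $\cW$.

\emph{Step 1: the field fluctuates between the scales $r$ and $L$.} Let $\mathcal F$ be the event that $|\la\hat\beta,\nabla\phi\ra|\le\frac12\gamma^2\log R$ for every $\hat\beta$. On $\cG(\by)$, \eqref{smear} gives $\|\hat\beta\|^2=2\gamma^2\log R+O(1)$ and $\la\beta(\by)-\hat\beta,\hat\beta\ra=O(1)$. So on $\mathcal F\cap\cG(\by)$,
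\[
\ee(\sigma\beta(\by))\le CR^{-\gamma^2/2}\,\ee\big(\sigma(\beta(\by)-\hat\beta)\big).
\]
By \eqref{gauge} and Lemma \ref{lem:adapt2}, $E[M_\sigma;\mathcal F]\le CR^{-\gamma^2/2}$. Proposition \ref{prop:kink} and Lemma \ref{lem:UI} then give $P(\cW\setminus\mathcal F)\ge c$ for all large $R$.

\emph{Step 2: the fluctuation comes from $h$.} For $z\in\mathbb R^2$ let $z'=(\min(z_1,t_*),z_2)$ and, with the Euclidean norm,
\[
\Psi(z)=\sum_j(-1)^j\log^+\frac L{2\max(2r,|z'-(t_*,\hat y_j)|)} .
\]
Let $\beta'$ be the rotated gradient of $\Psi$, taken on the centers of the plaquettes. It has no divergence, and to the right of $t_*$ it runs along the rows. On $\cW$, cut it off in each row at the zero $X(y)$. It then has divergence only on $A$, so $\la\beta',\nabla\zeta\ra=0$. Moreover
\[
\la\hat\beta,\beta'\ra=\la\hat\alpha,\beta'\ra=2s\log(R/4),\qquad\|\beta'\|^2=2\pi\log R+O(1),
\]
where the part to the right of $t_*$ contributes $O(N^{0.6}/r)$ to the norm. Given $A$, the variance of $\la\hat\beta,\nabla\zeta\ra$ is therefore at most
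\[
\|\hat\beta-\tfrac s\pi\beta'\|^2=2(\gamma^2-s^2/\pi)\log R+O(1).
\]
By \eqref{gamma}, $|\la\hat\beta,\nabla\zeta\ra|>\frac14\gamma^2\log R$ has conditional probability $O(R^{-3})$. Fix $R$ large. By Step 1 and a union bound, some $\hat\alpha$ satisfies $E[\la\hat\alpha,\nabla h\ra^2;\cW]\ge c_R$.

\emph{Step 3: summation over scales.} The form $\hat\alpha$ has opposite values on two half-lines of edges, of modulus at most $s\min(1,(t_*+1-x)_+/r)$. By \eqref{decay}, $\la\hat\alpha,\nabla h\ra$ is a combination of the $h_k(t_*)$ with coefficients $O(\min(|k|L,1/(|k|r)))$. These modes are orthogonal on $\cW$, by translation invariance. Hence
\[
\sum_{k\ne0}\min\Big(|k|L,\frac R{|k|L}\Big)^2E\big[|h_k(t_*)|^2;\cW\big]\ge c_R .
\]
Summing over the dyadic $L\in[N^{0.7},N^{0.9}]$ gives $E[\mathcal V(t_*);\cW]\ge c_R'\log N$. Since $\mathcal V(t_*)\le\mathcal V(t_-)$ on $\cW$, \eqref{width} completes the proof.
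\end{proof}

\subsection{Typical configurations}

It remains to prove Proposition \ref{prop:kink}. Fix $\by$. For $y_0\le y\le y_1+1$ let $\rho(y)=\min(y-y_0,y_1+1-y)$, and let $m(y)$ be affine with end values $m_0,m_1$. The zeros $(m_0,y_0)$ and $(m_1,y_1+1)$ are the \emph{corners}, and $\mathsf d(i)$ is one plus the distance from $i$ to the nearer corner. Define
\begin{align*}
I&=\{y\in S,\ |x-m(y)|\le3K+\rho(y)\},\\
O&=D_N\setminus\{y\in S,\ |x-m_0|\le4L\},\\
U&=\{y_0\le y\le y_1+1,\ x\le m(y)-2K-\rho(y)\}.
\end{align*}
We shall slide the diamond $I$ by $\sigma e_1$ and keep $O$ fixed. The complement of $O\cup(I+\sigma e_1)$ has a left part $\Lambda_\sigma$ and a right part $\Gamma_\sigma$. We omit the index $\sigma=0$, and put
\[
\Lambda^*=\Lambda\cap(\Lambda+e_1),\qquad\Gamma^*=\Gamma\cap(\Gamma+e_1).
\]

Let $\mathbb B$ be the set of edges which meet $\Lambda\cup(\Lambda+e_1)$. Their endpoints outside $\Lambda^*$ are called \emph{inner} if they lie in $I$, and \emph{outer} otherwise. The distances $d_{\rm in},d_{\rm out}$ to these two sets satisfy $d_{\rm in}+d_{\rm out}\ge c\,\mathsf d$, where $c$ depends on $K$. Let $\theta\in[0,\pi/2]$ be a Lipschitz function of $d_{\rm out}/(d_{\rm in}+d_{\rm out})$, equal to $0$ below $1/3$ and to $\pi/2$ above $2/3$. Then $|\nabla\theta|\le C/\mathsf d$. Let $\mathcal Z$ be the set of endpoints of the edges of $\mathbb B$ on which $\nabla\theta\ne0$. Every $i\in\mathcal Z$ satisfies
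\begin{equation}\label{central}
\mathsf d(i)\le C\quad\text{or}\quad\dist(i,(\Lambda^*)^c)\ge c\,\mathsf d(i).
\end{equation}
Let $\mathfrak h$ be harmonic in $\Lambda$ and equal to $\phi$ elsewhere, and put
\[
\Xi=\sum_{i\in\mathcal Z}\mathsf d(i)^{-2}\big(\mathfrak h(i)-\mathfrak h(i-e_1)+s\big)^2 .
\]

Finally, given $\phi$, declare the edges $\la i,j\ra$ \emph{open} independently with probabilities $(1-e^{-2\phi_i\phi_j})_+$. This is the Fortuin--Kasteleyn representation of the signs; compare \cite{Lu}. Given $|\phi|$ and the open edges, the clusters have independent signs, which are positive for clusters touching the boundary and symmetric otherwise.

\begin{lemma}\label{lem:typical}
For suitable $K$ and $K'$, the following hold together with probability at least $1/2$.
\begin{itemize}
\item[\rm(T1)] $|X(y)-x_*|\le N^{0.6}-1$ and $|X(y)-m_j|\le K+\delta|y-y_j|$ for all $y,j$.
\item[\rm(T2)] $\phi>0$ on $U$.
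\item[\rm(T3)] If $y\in S$, $\rho(y)\ge10K$ and $\rho(y)/2\le x-X(y)\le2\rho(y)$, then no open path from $(x,y)$ reaches distance $\rho(y)/4$.
\item[\rm(T4)] $|\phi|\le K'$ within distance $40K$ of the corners, and $\Xi\le K'$.
\end{itemize}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:profile} and Lemma \ref{lem:apriori}(1), (T1) has probability near one for large $K$. It implies
\begin{equation}\label{inside}
|X(y)-m(y)|\le K+1+\rho(y)/4 .
\end{equation}

At $(X(y)-r,y)$ we have $h\ge ar-F_r(y)$, and $\zeta$ has variance at most $r$. So $\phi\le0$ there with probability at most $Cr^{-4}$. By \eqref{inside}, the sites of $U$ have $r\ge K-1+\frac34\rho(y)$. Summing over them shows that (T2) also has probability near one.

For (T3) it suffices to show that a row with $\rho(y)=\rho$ fails with probability $O(\rho^{-2})$, uniformly in $K$. Let $g=\lceil\log^2\rho\rceil$. By Lemma \ref{lem:apriori} and Proposition \ref{prop:profile}, with probability $1-O(\rho^{-2})$ each row $y'$ within distance $\rho$ of $y$ has no $(g,4\rho)$-gap and satisfies
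\[
|X(y')-X(y)|\le\rho/8,\qquad Y(y')>X(y')+4\rho,\qquad\mathcal E(y')\le\rho^4 .
\]
Fix such an $A$, and a site $i$ as in (T3). Every site within distance $\rho/3$ of $i$ has a zero within distance $g$ in its row. Hence $h\le\rho^3$ there, and $G\le g$ on the diagonal. A random walk hits such a zero before moving by $2g$ with probability at least $c/g$. So the walk from $i$ reaches distance $\rho/4$ without hitting $A$ with probability at most $e^{-c\rho/g^2}$. For $j$ at distance $\lceil\rho/4\rceil$ from $i$ it follows that
\[
E\big[|\phi_i\phi_j|;\,i\leftrightarrow j\mid A\big]\le E[\phi_i\phi_j\mid A]=h_ih_j+G(i,j)\le\rho^Ce^{-c\rho/g^2}.
\]
Zeros carry no open edge, and at other sites $\phi$ has a bounded density. Thus $P(i\leftrightarrow j\mid A)\le C\rho^{-10}$, and we sum over $i$ and $j$.

Now fix $K$. Near the corners $\phi$ has bounded second moments, because $|\nabla_1h|\le s+|\omega|$ and $E\,\mathcal E(y)\le C$. On (T1), $\mathfrak h-h$ is the conditional mean of $\zeta$ given its values off $\Lambda$. Its variance at $i$ is at most $G(i,i)\le\mathsf d(i)$. By \eqref{central} and \eqref{interior}, its gradient at $i\in\mathcal Z$ has variance at most $C/\mathsf d(i)$. Therefore
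\[
E[\Xi;\text{(T1)}]\le C\sum_{i\in\Z^2}(1+|i|)^{-3}+C\sum_y(1+\rho(y))^{-2}E\,\mathcal E(y)\le C .
\]
So (T4) has probability near one on (T1) if $K'$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:kink}}

\emph{Sliding the diamond.} On $\cG(\by)$, the form $\beta(\by)$ is equivalent to
\[
\alpha'=\alpha_{\bp(\by)}-s\nabla\big(\tau1_{\{y\in S,\ x<m_0-4L\}}\big).
\]
This form equals $s\nabla1_{O^c}$ on the left side of the rectangle $O^c$, and on its two sides parallel to $e_1$ up to $x=m_j-3K$. It equals $-(s/T)e_1$ on $[0,T]\times S$ and vanishes elsewhere. By \eqref{gauge} we may replace $\beta(\by)$ by $\alpha'$.

The \emph{datum} $\eta$ of a configuration consists of $m_0,m_1$ and the values $\eta_i=|\phi_i|$, $i\in I\cup O$. Call it good if it comes from a configuration satisfying (T1), (T2) and (T4). For good $\eta$ and $\sigma\in\{0,\pm1\}$, consider the configurations with
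\[
|\phi_i|=\eta_i\quad(i\in O),\qquad|\phi_{i+\sigma e_1}|=\eta_i\quad(i\in I),
\]
in which these values are positive when $i\in U$, and $\Lambda_\sigma$ contains no zero. By \eqref{inside}, their contact line is that of $\eta$, moved by $\sigma$ in the rows of $S$. So they lie in $\cG(\by)$. The numbers $m_0,m_1$ are unchanged, so different data give disjoint sets of configurations.

Let $\mathsf w_\sigma(\eta)$ be their total weight, including the factor $\ee(\sigma\alpha')$, as a density with respect to $\prod(d\eta_i+\eps\delta_0)$. Let $\mathsf w_0^*$ be the part of $\mathsf w_0$ on which (T3) and (T4) hold. By Lemma \ref{lem:typical}, the integral of $\mathsf w_0^*$ over good data is at least $Z(\Omega)/2$. It thus suffices to prove
\begin{equation}\label{cross}
\mathsf w_+\mathsf w_-\ge c\,(\mathsf w_0^*)^2 ,
\end{equation}
since then $\mathsf w_++\mathsf w_-\ge2\sqrt c\,\mathsf w_0^*$.

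Up to a factor independent of $\sigma$, and a factor bounded above and below which comes from the edges near the corners,
\[
\mathsf w_\sigma=e^{\sigma f(\eta)}\,\mathsf W_\sigma\mathsf D_\sigma .
\]
The exponential comes from $[0,T]\times S$ and cancels in \eqref{cross}. The factor $\mathsf W_\sigma$ is the Gaussian partition function of $\Lambda_\sigma$, with boundary values $\eta$ on $O$ and $\eta(\cdot-\sigma e_1)-\sigma s$ on $I+\sigma e_1$. Here we have absorbed $\ee(\sigma\alpha')$ by lowering the field in $O^c$ by $\sigma s$. The factor $\mathsf D_\sigma$ is the partition function of a ferromagnet. Its variables are the field in $\Gamma_\sigma$ and the free signs of the datum, and it has a factor $e^{\phi_i\phi_j}$ for each edge not meeting $\Lambda_\sigma$. Let $\mathsf D_0^*$ be $\mathsf D_0$ restricted to (T3) and to the bound on $|\phi|$ in (T4). We prove the analogue of \eqref{cross} for each of the two factors.

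\medskip\noindent
\emph{The left side.} Let $\phi$ be the Gaussian field on $\Lambda$ with boundary values $\eta$. Let $\phi'$ be an independent one on $\Lambda+e_1$ with boundary values $\eta(\cdot-e_1)-s$. Each has partition function $\mathsf W_0$. Let $u$ be harmonic in $\Lambda^*$ and equal to $\phi'-\phi$ elsewhere, and put $u_1=u\sin^2\theta$. The map
\[
(\phi,\phi')\mapsto(\phi+u_1,\phi'-u_1)
\]
exchanges the values at inner sites, fixes those at outer sites, and translates those in $\Lambda^*$ by a function of the others. It is therefore a volume preserving bijection onto the pairs of configurations counted by $\mathsf W_+\mathsf W_-$, the second being translated by $e_1$ and lowered by $s$. Edges of $\mathbb B$ with two prescribed endpoints contribute equally before and after, except for two edges near the corners.

The energy on $\mathbb B$ increases by $\|\nabla u_1\|^2-\la\nabla(\phi'-\phi),\nabla u_1\ra$. Given the values off $\Lambda^*$, the mean of this is
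\[
-\big\la\nabla(u\cos^2\theta),\nabla(u\sin^2\theta)\big\ra\le\sum_{\la i,j\ra\in\mathbb B}|u_iu_j|\sin^2(\theta_i-\theta_j)\le C\sum_{i\in\mathcal Z}\frac{u_i^2}{\mathsf d(i)^2},
\]
where the first inequality holds edge by edge. The means of the $u_i$ contribute $\Xi\le K'$ to the expectation of the last sum. Their variances are
\[
(G_\Lambda-G_{\Lambda^*})(i,i)+(G_{\Lambda+e_1}-G_{\Lambda^*})(i,i).
\]
The first term is at most $\max_{j\in\Lambda\setminus\Lambda^*}G_\Lambda(j,i)$. Each such $j$ is adjacent to $\Lambda^c$. By \eqref{central} and Beurling's estimate, the term is at most $C\mathsf d(i)^{-1/2}\log2\mathsf d(i)$, and so is the second. The mean increase of the energy is thus bounded above, and Jensen's inequality gives $\mathsf W_+\mathsf W_-\ge c\,\mathsf W_0^2$.

\medskip\noindent
\emph{The right side.} Split the system counted by $\mathsf D_0$ into $\cI=I\cup(\Gamma\setminus\Gamma^*)$, $\Gamma^*$ and $\cO=O$. Split its translate by $e_1$ into $\cI'=I+e_1$, $\Gamma^*$ and the remainder $\cO'$. Then $\mathsf D_+$ belongs to $(\cI',\Gamma^*,\cO)$ and, after a translation, $\mathsf D_-$ belongs to $(\cI,\Gamma^*,\cO')$.

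Call an edge \emph{short} if it joins $\cI$ to $\cO$, or to a site of $\Gamma^*$ with $\rho<10K$, and likewise for the primed sets. Such edges lie within distance $40K$ of the corners. Let $Z$, $Z(\cI)$ and $Z(\cO)$ be the partition functions of $\Gamma^*$, $\cI\cup\Gamma^*$ and $\Gamma^*\cup\cO$, with the factors $e^{\phi_i\phi_j}$ of short edges omitted. Ginibre's inequality gives
\[
\mathsf D_+\ge Z(\cI')Z(\cO)/Z,\qquad\mathsf D_-\ge Z(\cI)Z(\cO')/Z .
\]
We claim that $\mathsf D_0^*\le CZ(\cI)Z(\cO)/Z$. The same proof gives this bound with $\cI',\cO'$, and then $\mathsf D_+\mathsf D_-\ge c(\mathsf D_0^*)^2$.

By (T4), omitting the short edges from $\mathsf D_0^*$ costs a bounded factor. Let $F$ be the product of $e^{\phi_i\phi_j}$ over the remaining edges between $\cI$ and $\Gamma^*$. Let $\mathcal K$ be the set of sites of $\Gamma^*$ joined to $\cO$ by open paths in $\Gamma^*\cup\cO$. By \eqref{inside} and (T3), $\mathcal K$ contains no variable of $F$.

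Consider the measure in which $\cI$ is independent of $\Gamma^*\cup\cO$. Condition on such a $\mathcal K$ and on the field on $\mathcal K\cup\cO$. The rest is the ferromagnet on $\cI$ and $\Gamma^*\setminus\mathcal K$, with an extra factor $e^{-|\phi_i||\phi_j|}$ for each closed edge leaving $\mathcal K\cup\cO$. By Ginibre's inequality, removing these factors and restoring $\mathcal K$ can only increase the mean of $F$. So this conditional mean is at most the mean of $F$ for independent $\cI$ and $\Gamma^*$. Integrating over the conditioning gives the claim, and \eqref{cross} follows. \qed

\section{The rigidity estimate: Proof of \eqref{rigid}}

In this section $\eps$ is large and all constants are absolute. Only the threshold for $N$ depends on $a,b,\eps$.

\subsection{Preliminaries}

Let $\mathcal A$ be an event depending on the rows of an interval of dyadic length $\ell\le N/2$. Let $\mathfrak z(\mathcal A)$ be the probability that all its $N/\ell$ reflections occur, raised to the power $\ell/N$. This is the Schatten $N/\ell$-norm of $T_0^\ell$ with the indicator of $\mathcal A$ inserted. Hence $\mathfrak z$ is monotone and subadditive, and $P\le\mathfrak z$. By H\"older's inequality, if several events live on subintervals of dyadic lengths with disjoint interiors, then $\mathfrak z$ of their intersection is at most the product of their values. Proposition \ref{prop:excess} gives
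\begin{equation}\label{var}
\mathfrak z\big(\text{the total variation of $X$ on $[0,\ell]$ is at least }v\big)\le e^{C\ell-cs^2v}.
\end{equation}

Let $e(y)$ be the sum of $\omega^2$ over the edges $\la(x,y),(x+1,y)\ra$, with weights $(1+|x-X(y)|)^{-2}$. Then
\begin{equation}\label{local}
E\exp\Big\{\frac1{16}\sum_yw(y)e(y)\Big\}\le\exp\Big\{C\sum_yw(y)\Big\}\qquad(0\le w\le1).
\end{equation}
Indeed, by Jensen's inequality we may replace $h$ by $\phi$ in $e(y)$, which makes it a function of one row. By \eqref{chess1} we may then take $w\equiv1$. This case follows from \eqref{excess}, because $\nabla\zeta$ has covariance at most the identity and the weights sum to $O(N)$.

Put $\ell_j=2^{\lfloor(3/2)^j\rfloor}$, so that $\ell_{j+1}\asymp\ell_j^{3/2}$. A \emph{$j$-block} is a closed interval of length $\ell_j$ with endpoints in $\frac12\ell_j\Z$. Fix a large $j_0$. Let $\theta_j=0$ for $j\le j_0$, and $\theta_{j+1}=\theta_j+\ell_j^{-0.1}$ for $j\ge j_0$. Then $\sup_j\theta_j$ is small. A $j$-block $B$ is \emph{good with level} $z\in\Z$ if
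\[
\sum_{y\in B}|X(y)-z|^3\le\theta_j\ell_j,
\]
where the endpoints are counted with weight $1/2$. If there is no such $z$, it is \emph{bad}. Good $j$-blocks which overlap by half their length have the same level.

\subsection{The cost of a kink}

Let $j\ge j_0$ and $\ell_{j+1}\le N/2$. Write $\ell=\ell_j$ and $H=\lceil\ell^{0.02}\rceil$, and let $r$ be the least power of two above $\ell^{1.3}$. We say that $[-r,r]$ \emph{carries a kink} if $X$ oscillates by at most $H$ on it, all $j$-blocks in $[-r,-\ell]$ are good with a level $z_-$, and all those in $[\ell,r]$ are good with a level $z_+\ne z_-$.

\begin{lemma}\label{lem:cost}
If $j_0$ and $s$ are large, this event has $\mathfrak z\le\ell^{-40}$.
\end{lemma}

\begin{proof}
Fix $z_\pm-X(-r)$ and $X(r)-X(-r)$, at the cost of a factor $(2H+1)^3$. If all $m=N/2r$ reflections of the resulting event occur, they share the same levels $z_\pm$. Fixing these costs a factor $N^{1/m}\le2$. By \eqref{position} and \eqref{excess}, we may assume $|z_\pm-x_*|\le N^{0.9}$, up to an event of probability $e^{-N^{3/2}}$.

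Put $t=z_--2H$, so that $X\ge t+H$ everywhere. We claim that for $z=z_\pm$,
\begin{equation}\label{poisson}
\Big|h(t,y)-aN\Big(1-\frac tz\Big)\Big|\le C\sum_{y'}\frac H{(H+|y-y'|)^2}\Big(s|X(y')-z|^3+\frac{e(y')}s\Big).
\end{equation}
For the upper bound, $h$ is subharmonic on $\{x\le z\}$. Summing $|\nabla_1h|\le s+|\omega|$ along the row gives $h(z,y')\le2s|X(y')-z|^3+e(y')/s$. Now use the bound on the Poisson kernel of a half-plane. For the lower bound, stop a random walk from $(t,y)$ on $A\cup\{x=0\}\cup\{x=z\}$. A zero $(x',y')$ with $x'<z$ is reached with probability at most $C(z-x')H/(H+|y-y'|)^2$, by the bound on the Green's function of a half-plane. It causes a deficit of at most $2s(z-x')$. Summing over $X(y')\le x'<z$ proves \eqref{poisson}.

On $[-r,r]$ let
\[
f(y)=\operatorname{sgn}(z_+-z_-)\sum_k2^{-k}\big(1_{[2^k,2^{k+1})}(y)-1_{[2^k,2^{k+1})}(-y)\big),
\]
where the sum runs over the $J\asymp\log\ell$ values of $k$ with $4\ell\le2^k\le r/4$. Extend $f$ to $\T$ by reflections. The two values of $aN(1-t/z_\pm)$ differ by at least $3s/4$. When \eqref{poisson} is averaged over $y\in[2^k,2^{k+1})$, the terms $|X(y')-z_+|^3$ contribute $O(\theta_j)$ from $y'\in[2^{k-1},2^{k+2}]$, and $O(H^4/\ell)$ from the other $y'$. The same holds on the negative side. Both errors are small, so
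\[
\la f,h(t,\cdot)\ra\ge\tfrac12smJ-\frac Cs\sum_yw(y)e(y),
\]
with deterministic weights $0\le w\le1$ of total mass $O(mJ)$. Hence either $\sum we\ge cs^2mJ$ or $\la f,h(t,\cdot)\ra\ge smJ/4$. The first event has probability at most $e^{(C-cs^2)mJ}$ by \eqref{local}.

For any $g$, $\la f,g\ra$ is a sum of $mJ$ differences of averages of $g$. By the Cauchy--Schwarz inequality,
\[
\la f,g\ra^2\le CmJ\sum_{y\ne y'}\frac{(g(y)-g(y'))^2}{|y-y'|^2}.
\]
The last quadratic form has symbol of order $|k|$. The function $f$ has mean zero and period $4r\le t$, so $Q_k\ge c|k|$ on its spectrum. Thus $\la f,Q^{-1}f\ra\le CmJ$, and the second event has probability at most $e^{-cs^2mJ}$ by Lemma \ref{lem:Neumann}. Taking $m$th roots proves the lemma.
\end{proof}

\subsection{Induction on scales}

\begin{lemma}\label{lem:induct}
If $j_0$ is large and $s\ge s_0(j_0)$, then $\mathfrak z(B\text{ is bad})\le\ell_j^{-20}$ for every $j$-block $B$ with $\ell_j\le N/2$.
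\end{lemma}

\begin{proof}
For $j\le j_0$ use \eqref{var} with $v=1$. Assume the bound up to some $j\ge j_0$, and let $B$ be a $(j+1)$-block. With $\ell,H,r$ as above, we exclude four events inside $B$.
\begin{itemize}
\item[(a)] There are two bad $j$-blocks with disjoint interiors. Here $\mathfrak z\le C\ell^{-39}$.
\item[(b)] For some $k\in[j-12,j]$, a $(k+1)$-block contains more than $1000$ bad $k$-blocks. Then $500$ of them have disjoint interiors. Since $\ell_k\ge\ell^{0.007}$, we get $\mathfrak z\le\ell^2\sum_k(C\ell_k^{-19})^{500}\le\ell^{-40}$.
\item[(c)] On some $(j-12)$-block the total variation of $X$ exceeds $\ell_{j-12}$. By \eqref{var}, $\mathfrak z\le\ell^{-40}$.
\item[(d)] A translate of $[-r,r]$ by a multiple of $\ell/2$ carries a kink. By Lemma \ref{lem:cost}, $\mathfrak z\le\ell^{-39}$.
\end{itemize}
These bounds add up to less than $\ell_{j+1}^{-20}$. We show that $B$ is good if none of the events occurs.

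The level is constant along a run of overlapping good blocks, and each of them attains it. Since (b) fails, the maximal oscillation of $X$ on a $k$-block grows by a factor at most $3002$ from $k$ to $k+1$. Since (c) fails, the oscillation on $B$ is at most $3002^{13}\ell_{j-12}\le H$.

Since (a) fails, the bad $j$-blocks lie in one interval $[y-\ell,y+\ell]$ with $y\in\frac\ell2\Z$. Since (d) fails, either $y$ is within $r$ of an end of $B$, or the levels on its two sides agree. So $B$ is tiled by good $j$-blocks of one level $z$, apart from a set of length $O(r)$. Therefore
\[
\sum_{y\in B}|X(y)-z|^3\le\theta_j\ell_{j+1}+CH^3r\le\theta_{j+1}\ell_{j+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{rigid}]
Let $j_*$ be the largest $j$ with $\ell_j\le N/2$, and let $z$ be a most frequent value of $X$. Given $y$, choose nested $j$-blocks $B_j\ni y$, and put $B_{j_*+1}=\T$. For $j_0\le j\le j_*$ let $\mathcal A_j$ be the event that $B_{j+1}$ contains a bad $j$-block. By Lemma \ref{lem:induct}, $P(\mathcal A_j)\le C\ell_j^{-19}$.

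If no $\mathcal A_k$ with $k\ge j$ occurs, where $j\le j_*$, then $B_j,\dots,B_{j_*}$ are all good with level $z$. In particular $X(y)=z$ if none of the events occurs. Otherwise let $\mathcal A_j$ be the last one which does. Then $X$ attains $z$ on $B_{j+1}$, so $|X(y)-z|$ is at most the oscillation of $X$ there. By \eqref{var}, this oscillation has fourth moment at most $C\ell_j^6$. The Cauchy--Schwarz inequality gives
\[
E(X(y)-z)^2\le C\sum_{j\ge j_0}\ell_j^{3-19/2}.
\]
The right side is less than $\eta/4$ if $j_0$ is large, and \eqref{rigid} follows.
\end{proof}

\end{document}
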